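\documentclass{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{pro}{\sc Proposition}
\newtheorem{thm}[pro]{\sc Theorem}
\newtheorem{lem}[pro]{\sc Lemma}
\newtheorem{cor}[pro]{\sc Corollary}
\newtheorem*{thmintro}{\sc Th\'eor\`eme}
\theoremstyle{definition}
\newtheorem*{dei}{\sc Definition}
\newtheorem*{Rq}{\sc Remark}
\newtheorem*{exem}{\sc Examples}

\newcommand{\Sy}{\mathbb{S}}
\newcommand{\Li}{\mathcal{L}ie}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\ad}{ad}

\begin{document}

Algebra / \emph{Alg\`ebre}
\vskip20pt

\begin{center}
{\huge\bf Koszul complexes, nil-algebras\\[4pt] and the size of graph homology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip20pt\hrule\vspace{15pt}

\textbf{Abstract}\\

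The commutative graph complexes govern the deformations of the PROP of Lie bialgebras. We bound their homology uniformly in the loop order $g$ and in the degree. The part lying within distance $J$ of the trivalent degree has dimension at most $3\,g!\,\big(9/\log\frac{g}{J+2}\big)^g$. For $J=o(g)$, this is smaller than $g!$ by more than any exponential factor. The proof combines an acyclic Koszul complex with the Nagata--Higman--Razmyslov theorem on nil-algebras.\\

\textbf{R\'esum\'e}\\

\textbf{Complexes de Koszul, nil-alg\`ebres et taille de l'homologie des graphes.} Nous majorons l'homologie des complexes de graphes commutatifs, uniform\'ement en le nombre de boucles $g$ et en le degr\'e. \`A distance $o(g)$ du degr\'e trivalent, sa dimension est inf\'erieure \`a $g!/M^g$ pour tout $M$ et pour $g$ assez grand.\\

\hrule\vskip25pt

\subsection*{Version fran\c caise abr\'eg\'ee}$\ $\\

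Notons $H_j(g,n)$ l'homologie du complexe des graphes connexes \`a $g$ boucles et $n$ pattes num\'erot\'ees, en exc\`es $j=\sum_v(\mathrm{val}(v)-3)$. Le recollement de deux pattes fait de ces espaces un module sur le PROP des alg\`ebres de Lie. L'acyclicit\'e d'un complexe de Koszul montre que ce module est parfait, \`a des termes d'exc\`es inf\'erieur pr\`es. Or la th\'eorie des nil-alg\`ebres permet de r\'e\'ecrire tout long crochet it\'er\'e \`a l'aide d'op\'erations tr\`es sym\'etriques. On en d\'eduit l'\'enonc\'e suivant.

\begin{thmintro}
Pour $n,J\ge 0$ et $g>J+2$, on a
$$\sum_{j\le J}\dim H_j(g,n)\ \le\ 3\,(g+n)!\left(\frac{9}{\log\big(g/(J+2)\big)}\right)^{g}.$$
\end{thmintro}

Cette estimation s'applique aux d\'eformations du PROP des big\`ebres de Lie et \`a la cohomologie de poids maximal de $\mathcal M_g$.

\vskip10pt\hrule\vskip30pt

\section*{\bf Introduction}

B. Vallette's Koszul duality for PROPs \cite{V} provides the minimal model of the PROP of Lie bialgebras. By S. Merkulov and T. Willwacher \cite{MW,W2}, the deformations of this model are controlled by the commutative graph complex of M. Kontsevich \cite{K}. The same complex computes the top weight cohomology of the moduli spaces of curves \cite{CGP}.

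In loop order $g$, its homology occupies a range of about $g$ degrees. The degree farthest from the trivalent graphs is now known completely \cite{W1,O,W3,NW}. The total dimension is at least $g!/7^g$ for large even $g$, by M. Borinsky \cite{B}. One would like to know how these classes are distributed among the degrees.

At the end of the range opposite to the trivalent graphs, good upper bounds follow from V. Turchin's model \cite{T}. At the trivalent end, counting graphs gives bounds of the form $C^g g!$, and D. Zagier's bound for Vassiliev invariants \cite{Z} has the same form. We know of no better published bound in a growing range of degrees.

We prove that the constant $C$ tends to $0$ as one approaches the trivalent end, at an explicit rate (Theorem~\ref{main}). Hence graph homology is super-exponentially small, compared to $g!$, at distance $o(g)$ from either end. The new ingredient is a growth inequality for modules over the PROP of Lie algebras (Theorem~\ref{nil}).

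This falls short of a full answer. We expect almost all the homology to lie near the middle of the range, and we do not prove it.\\

\noindent The ground field has characteristic $0$. The group of permutations of a finite set $S$ is denoted by $\Sy_S$. The letter $o$ stands for a distinguished extra label.

\section{\bf Lie-modules and graph complexes}

\subsection{Lie-modules}

We consider representations of the PROP generated by the operad $\Li$, graded so that the bracket has weight one.

\begin{dei}[Lie-module]
A \emph{Lie-module} is a collection of finite dimensional vector spaces $M_g(S)$, for $g\geq0$ and $S$ a finite set, functorial for bijections, together with natural maps
$$b_{a,a'}\colon M_g(S\sqcup\{a,a'\})\longrightarrow M_{g+1}(S\sqcup o).$$
These maps are antisymmetric in $a,a'$, they commute when applied to disjoint pairs, and they satisfy the Jacobi identity. We set $M_g=0$ for $g<0$.
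\end{dei}

These are the defining relations of the PROP. So a multilinear Lie polynomial in a set of variables $B$ defines a map $M_g(S\sqcup B)\to M_{g+|B|-1}(S\sqcup o)$, and substitution of polynomials corresponds to composition of maps.

\begin{dei}[Abelianization]
The $\Sy_S$-module $M^{\ab}_g(S\sqcup o)$ is the cokernel of
$b_{a,a'}\colon M_{g-1}(S\sqcup\{a,a'\})\to M_g(S\sqcup o)$.
\end{dei}

\subsection{The growth series}

For an $\Sy_S$-module $V$, put
$$\|V\|=\max_\rho\ \frac{[V:\rho]}{\dim\rho},$$
where $\rho$ runs over the irreducible representations and $[V:\rho]$ is the multiplicity. This number is subadditive on short exact sequences, does not increase on subquotients, and is unchanged by a twist by the signature. Moreover $\dim V\le |S|!\,\|V\|$.

\begin{dei}[Growth series]
Given a collection of $\Sy_S$-modules $M_g(S\sqcup o)$, we put
$$m_g=\sup_S\ \frac{|S|!}{(|S|+g)!}\,\big\|M_g(S\sqcup o)\big\|\in[0,\infty],\qquad f_M(x)=\sum_{g\geq0}m_g\,x^g.$$
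The symbol $\preceq$ denotes the coefficientwise order on series.
\end{dei}

\begin{lem}\label{sym}
Let $B$ be a set with $b$ elements and let $G$ be a subgroup of $\Sy_B$. The $\Sy_S$-module of $G$-coinvariants satisfies
$$\frac{|S|!}{(|S|+g)!}\,\big\|M_{g-b}(S\sqcup B\sqcup o)_G\big\|\le\frac{m_{g-b}}{|G|}.$$
\end{lem}

\begin{proof}
Consider $V=M_{g-b}(S\sqcup B\sqcup o)$ as an $\Sy_{S\sqcup B}$-module. By definition,
$$\|V\|\le m_{g-b}\,\frac{(|S|+g)!}{(|S|+b)!}.$$
Let $W$ be induced from the representation $\rho\otimes 1$ of $\Sy_S\times G$ to $\Sy_{S\sqcup B}$. Frobenius reciprocity gives
$$[V_G:\rho]=\dim\mathrm{Hom}_{\Sy_{S\sqcup B}}(W,V)\le\|V\|\dim W=\|V\|\,\frac{(|S|+b)!}{|S|!\,|G|}\,\dim\rho. \qedhere$$
\end{proof}

\subsection{Graph complexes}

Fix an integer $d$, of which only the parity matters. We use finite connected graphs with univalent \emph{external} vertices labeled bijectively by $S$, and with \emph{internal} vertices of valence at least $3$. An edge ending at an external vertex is a \emph{leg}. Loops and multiple edges are allowed, and so is a single edge between two external vertices.

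An orientation is an ordering of the internal vertices, which have degree $d$, and of the edges, which have degree $1-d$, together with a direction on each edge. Reordering produces the Koszul sign, and reversing an edge produces the sign $(-1)^d$.

\begin{dei}[Graph complex]
The complex $\G(g,S)$ is spanned by the oriented graphs with first Betti number $g$, modulo isomorphisms and these sign rules. Its differential $\delta$ splits an internal vertex in all possible ways. The new vertex and the new edge, directed towards it, are placed first.

The \emph{excess} of a graph is $j=\sum_v(\mathrm{val}(v)-3)$, summed over the internal vertices. The differential lowers it by one. We denote the homology by $H_j(g,S)$, or by $H_j(g,n)$ when $|S|=n$.
\end{dei}

A graph of excess $j$ has $2g-2+|S|-j$ internal vertices.

For a set $B$ of $r\geq2$ labels, define
$$l_B\colon \G(g,S\sqcup B)\longrightarrow\G(g+r-1,S\sqcup o)$$
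as follows. Merge the external vertices in $B$ into one new internal vertex $w$, and add a leg directed from $o$ to $w$. The vertex $w$ and the new leg are placed first. This map is odd and symmetric in $B$, and it raises the excess by $r-2$. Two such maps on disjoint sets anticommute. By listing the splittings of $w$, one gets
\begin{equation}\label{linf}
\delta\, l_B+l_B\,\delta=-\sum_{B'\subsetneq B,\ |B'|\geq2} l_{(B\setminus B')\sqcup o'}\circ l_{B'},
\end{equation}
where $o'$ is the label created by $l_{B'}$.

\begin{pro}\label{module}
For each $j$, the spaces $H_j(g,S)\otimes\Lambda^{|S|}(k^S)$ form a Lie-module, where $k$ is the ground field. Moreover $H_j(0,S\sqcup o)=0$ for $j\neq0$, and $\|H_0(0,S\sqcup o)\|\le1$.
\end{pro}

\begin{proof}
By \eqref{linf}, the maps $l_{\{a,a'\}}$ act on homology, where the sum of their three composites on a three-element set vanishes. Put $b_{a,a'}=l_{\{a,a'\}}\otimes(o\wedge\iota_{a'}\iota_a)$, where $\iota$ denotes contraction in the exterior algebra. This map is antisymmetric. On disjoint pairs both tensor factors anticommute, so the maps commute. In a double bracket, the second factor is $o\wedge\iota_{a''}\iota_{a'}\iota_a$. It is invariant under cyclic permutations, which gives the Jacobi identity.

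Up to suspension, $\G(0,S\sqcup o)$ is the cobar construction on the Koszul dual cooperad of $\Li$. The operad $\Li$ is Koszul \cite{GK}, so the homology lies in excess $0$ and is $\Li(S)$, possibly twisted by the signature. This is a quotient of the regular representation of $\Sy_S$.
\end{proof}

The next statement is due to V. Turchin and T. Willwacher \cite{TW}. We recall its proof.

\begin{pro}\label{oneleg}
For $g\geq2$, the space $H_j(g,0)$ embeds into $H_{j+1}(g,1)$.
\end{pro}

\begin{proof}
Let $\alpha$ be the sum over all ways of attaching a leg to a vertex. It commutes with $\delta$ up to a global sign. Indeed, the terms with the leg in the middle of an edge arise from both ends of that edge, with opposite signs.

Let $\pi$ delete the leg and multiply by $r-2$, where $r$ is the remaining valence of the vertex which carried it. In particular $\pi$ vanishes if this vertex was trivalent. When a vertex of valence $r$ splits into vertices of valences $r_1$ and $r_2$, we have $(r_1-2)+(r_2-2)=r-2$. So $\pi$ also commutes with $\delta$ up to sign. Finally, $\pi\alpha$ is the multiplication by $\sum_v(\mathrm{val}(v)-2)=2g-2\neq0$.
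\end{proof}

\section{\bf Koszul complex and nilpotence}

\subsection{The Koszul complex}

We first bound the abelianization of graph homology.

\begin{dei}[Koszul complex]
Put
$$\K(g,S)=\bigoplus_{r\geq1}\K_r,\qquad \K_r=\G\big(g-r+1,\,S\sqcup\{1,\dots,r\}\big)_{\Sy_r}.$$
The $r$ unlabeled legs are called \emph{special}. The differential is $\delta+\sum_B l_B$, where $B$ runs over the sets of at least two special legs, and the leg created by $l_B$ is special.
\end{dei}

This map squares to zero by \eqref{linf} and by the anticommutation rule. It raises the number of internal vertices by one. The integer $g$ is the first Betti number of the graph obtained by joining all the special legs at one point.

\begin{pro}\label{acyclic}
For $g\geq1$, the complex $\K(g,S)$ is acyclic.
\end{pro}

\begin{proof}
We argue by induction on $2g+|S|$.

Take a graph in $\K_1$. As $g\geq1$, its special leg ends at an internal vertex $w$. Remove this leg and $w$, and turn the other half-edges at $w$ into special legs. We call the resulting connected components the \emph{branches}. A loop at $w$ is a branch, and so is a labeled leg at $w$.

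The branches are graphs of complexes $\K(g_i,S_i)$, with $\sum g_i=g$ and $\bigsqcup S_i=S$. Each of them satisfies $2g_i+|S_i|\geq1$, since a tree has at least two ends.

Splitting a vertex other than $w$ does not change the number of branches. Splitting $w$ moves a set $B$ of half-edges onto a new vertex, away from the special leg, and merges the branches which meet $B$. So the number of branches never increases, and it is preserved exactly when $B$ lies in a single branch.

For $p\geq1$, let $F^p$ be spanned by the $\K_r$ with $r\geq2$ and by the graphs of $\K_1$ with at most $p$ branches. If $B$ consists of all the special legs, then $l_B$ produces a graph with one branch. Hence the $F^p$ form a finite filtration by subcomplexes.

The graphs of $\K_1$ with one branch span a subcomplex of $F^1$. The quotient is $\bigoplus_{r\geq2}\K_r$, and the component of the differential from the quotient to the subcomplex merges all the special legs. This component is bijective, so $F^1$ is acyclic.

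Let $p\geq2$. On $F^p/F^{p-1}$, the differential acts on each branch by the differential of $\K(g_i,S_i)$. Here $B$ may contain all the special legs of a branch, because another branch keeps the valence of $w$ at least $3$. So, up to a shift,
$$F^p/F^{p-1}\cong\Big(\bigoplus\ \K(g_1,S_1)\otimes\dots\otimes\K(g_p,S_p)\Big)_{\Sy_p}.$$
In each summand some $g_i$ is positive, and $2g_i+|S_i|<2g+|S|$. This factor is acyclic by induction. Hence $F^p/F^{p-1}$ is acyclic.
\end{proof}

\begin{Rq}
We claim no novelty for this proposition. It is a form of the computation of the cohomology of the operad of graphs \cite{LV,SW}, and it appears for unlabeled legs in \cite{KWZ}. The use of cut vertices goes back to \cite{CGV}. The fact that graph homology is generated from trees by Massey products is studied in \cite{Wa}.
\end{Rq}

Let $f_j(x)=\sum_g h_{g,j}x^g$ be the growth series of the Lie-module $H_j$ of Proposition~\ref{module}, and let $f_j^{\ab}(x)$ be that of its abelianization. The twist by the signature does not affect them. We put
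$$f(x,u)=\sum_j f_j(x)\,u^j,\qquad f^{\ab}(x,u)=\sum_j f_j^{\ab}(x)\,u^j.$$

\begin{cor}\label{abel}
We have
$$f^{\ab}\preceq 1+A\,f,\qquad\text{where}\qquad A(x,u)=\sum_{m\geq2}\frac{u^{m-1}x^m}{m!}.$$
\end{cor}

\begin{proof}
The constant term accounts for $g=0$, by Proposition~\ref{module}.

Let $g\geq1$, and consider the subcomplexes $\K_1\subset\K_{\le2}=\K_1\oplus\K_2$ of $\K=\K(g,S)$. The connecting map $H(\K_2)\to H(\K_1)$ is the bracket. Its cokernel therefore embeds into $H(\K_{\le2})$. By Proposition~\ref{acyclic}, this space is isomorphic to $H(\K/\K_{\le2})$, taken with one internal vertex less.

Filter $\K/\K_{\le 2}$ by $r$ and count the vertices. We find that the cokernel of the bracket in $H_j(g,S\sqcup o)$ is isomorphic, as an $\Sy_S$-module, to a subquotient of
$$\bigoplus_{r\geq3}H_{j-r+2}\big(g-r+1,\,S\sqcup\{1,\dots,r\}\big)_{\Sy_r}.$$
Put $m=r-1$ and name the last leg $o$. The $\Sy_r$-coinvariants are a quotient of the $\Sy_m$-coinvariants. By Lemma~\ref{sym}, this summand contributes at most $h_{g-m,\,j-m+1}/m!$.
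\end{proof}

\subsection{The nilpotence inequality}

We use the Nagata--Higman theorem with the bound of Yu. Razmyslov \cite{R}: \emph{over a field of characteristic $0$, a non-unital associative algebra which satisfies the identity $t^\nu=0$ also satisfies $t_1t_2\cdots t_{\nu^2}=0$.}

\begin{thm}[Nilpotence inequality]\label{nil}
For every Lie-module $M$ and every integer $\nu\geq1$, we have
$$f_M\ \preceq\ \big(1+x+\dots+x^{\nu^2-1}\big)\,f_{M^{\ab}}+\frac{(e^x-1)^\nu}{\nu!}\,f_M.$$
\end{thm}

\begin{proof}
Put $N=\nu^2$. Let $\Gamma^i\subset M_g(S\sqcup o)$ be the image of the map
$$M_{g-i}\big(S\sqcup\{a_1,\dots,a_i\}\sqcup\{y\}\big)\longrightarrow M_g(S\sqcup o)$$
defined by the Lie monomial $\ad(a_1)\cdots\ad(a_i)\,y$. Thus $\Gamma^0=M_g(S\sqcup o)$. The monomial for $i+1$ is obtained from the monomial for $i$ by substituting $[a_{i+1},y]$ for $y$. So $\Gamma^{i+1}\subset\Gamma^i$, and $\Gamma^i/\Gamma^{i+1}$ is a quotient of $M^{\ab}_{g-i}(S\sqcup\{a_1,\dots,a_i\}\sqcup y)$, with distinguished label $y$. By Lemma~\ref{sym} with $G$ trivial, the layers $0\le i<N$ give the first term of the inequality.

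It remains to bound $\Gamma^N$. In a free associative algebra, write
$$s_q(w_1,\dots,w_q)=\sum_{\sigma\in\Sy_q}w_{\sigma(1)}\cdots w_{\sigma(q)}.$$
The identity $t^\nu=0$ is equivalent to its linearization $s_\nu=0$. By Razmyslov's theorem, the word $a_1\cdots a_N$ is therefore a linear combination of multilinear terms $w'\,s_\nu(w_1,\dots,w_\nu)\,w''$. Here the $w_i$ are non-empty words, and $w'$, $w''$ may be empty. The formula
$$a\,s_\nu(w_1,\dots,w_\nu)=s_\nu(w_1,\dots,w_\nu)\,a+\sum_{i}s_\nu(w_1,\dots,[a,w_i],\dots,w_\nu)$$
allows us to suppose that $w'$ is empty. By the Poincar\'e--Birkhoff--Witt theorem, each $w_i$ is a linear combination of terms $s_{q}(v_1,\dots,v_q)$, where $q\geq1$ and the $v$'s are Lie monomials in disjoint sets of letters.

For a sequence $p=(p_1\geq\dots\geq p_\nu\geq1)$, let $B_p$ be a set of $|p|=\sum p_i$ letters $z_{i,c}$, with $1\le c\le p_i$. Define the Lie polynomial
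$$E_p=\ad\Big(s_\nu\big(s_{p_1}(z_{1,1},\dots,z_{1,p_1}),\dots,s_{p_\nu}(z_{\nu,1},\dots,z_{\nu,p_\nu})\big)\Big)\,y,$$
where $\ad$ is extended multiplicatively to associative polynomials. We have shown that $\ad(a_1)\cdots\ad(a_N)\,y$ is a linear combination of polynomials $E_p$ in which Lie monomials have been substituted for the $z_{i,c}$, and $\ad(w'')\,y$ for $y$. Since substitution corresponds to composition, $\Gamma^N$ is contained in the sum of the images of the maps
$$E_p\colon M_{g-|p|}(S\sqcup B_p\sqcup y)\longrightarrow M_g(S\sqcup o).$$

Let $n_q$ be the number of indices $i$ with $p_i=q$. The polynomial $E_p$ is invariant under the subgroup $G_p=\prod_q\Sy_q\wr\Sy_{n_q}$ of $\Sy_{B_p}$. So the map $E_p$ factors through the $G_p$-coinvariants. By Lemma~\ref{sym}, the contribution of $\Gamma^N$ is at most $f_M$ multiplied by
$$\sum_p\frac{x^{|p|}}{|G_p|}=\sum_{\sum n_q=\nu}\ \prod_{q\geq1}\frac1{n_q!}\Big(\frac{x^q}{q!}\Big)^{n_q}=\frac{(e^x-1)^\nu}{\nu!}.\qedhere$$
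\end{proof}

\begin{Rq}
For any fixed $x$, the factor $(e^x-1)^\nu/\nu!$ tends to $0$ as $\nu$ grows. This is why a nearly perfect Lie-module is small. The use of polynomial identities to bound multilinear dimensions is in the spirit of A. Regev \cite{Re}.
\end{Rq}

\subsection{The size of graph homology}

We now apply this inequality to each excess.

\begin{thm}\label{main}
Let $d$ be even or odd, and let $n\geq0$.
\begin{enumerate}
\item For all integers $J\geq0$ and $g>J+2$, we have
$$\sum_{j\le J}\dim H_j(g,n)\ \le\ 3\,(g+n)!\left(\frac{9}{\log R}\right)^{g},\qquad\text{where}\quad R=\frac{g}{J+2}.$$
As $R\to\infty$, the constant $9$ may be replaced by $2+o(1)$.
\item For $g\geq2$, we have $H_j(g,n)=0$ when $j\geq g$, and
$$\dim H_{g-i}(g,n)\le\frac{(g+n)!}{g!}\;i^{\,g}\qquad\text{for } i\geq1.$$
\end{enumerate}
\end{thm}

The first assertion is the new one. The second is essentially contained in \cite{T}.

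\begin{proof}
The definition of the growth series and Proposition~\ref{oneleg} give
\begin{equation}\label{dim}
\dim H_j(g,n)\le(g+n-1)!\;h_{g,j}\quad(n\geq1),\qquad\dim H_j(g,0)\le g!\;h_{g,j+1}\quad(g\geq 2).
\end{equation}

\emph{A first bound.} By Lemma~\ref{sym} with $G$ trivial, the image of the bracket contributes at most $xf$. So $f\preceq f^{\ab}+xf\preceq1+(x+A)f$. The series $x+A=(e^{ux}-1)/u$ is divisible by $x$. By induction on $g$, all the $h_{g,j}$ are finite and
\begin{equation}\label{crude}
f\preceq\sum_{i\geq0}\Big(\frac{e^{ux}-1}{u}\Big)^i.
\end{equation}
For $g\geq1$, it follows that $h_{g,j}=0$ when $j\geq g$, and that $h_{g,g-i}\le i^g/g!$. Together with \eqref{dim}, this proves (2).

At $u=1$, the right-hand side of \eqref{crude} is $1/(2-e^x)$. Its coefficients satisfy $c_0=1$ and $c_g=\sum_{m\geq1}c_{g-m}/m!$. By induction, $c_g\le(\log2)^{-g}$. Hence
\begin{equation}\label{total}
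\sum_jh_{g,j}\le(3/2)^g.
\end{equation}

\emph{The main bound.} Fix $\nu$ and put
$$N=\nu^2,\qquad P=1+x+\dots+x^{N-1},\qquad E=\frac{(e^x-1)^\nu}{\nu!}.$$
Theorem~\ref{nil}, applied to each $H_j$, and Corollary~\ref{abel} give $f\preceq P+(PA+E)f$. As $PA+E$ is divisible by $x$, we get
\begin{equation}\label{geom}
f\preceq P\sum_{i\geq0}(PA+E)^i.
\end{equation}
Let now $x\geq2$ be a real number, and choose
$$\nu=\lceil e^{x+1}\rceil,\qquad u=\frac{1}{2\,x^{N+2}}.$$
Then $\nu\geq21$. Stirling's inequality $\nu!\geq\sqrt{2\pi\nu}\,(\nu/e)^\nu$ gives $E\le1/\sqrt{2\pi\nu}<1/10$. We also have $P\le x^N$. Since $ux\le1$, we have $A\le ux^2$, so $PA\le1/2$. By \eqref{geom}, the series $f$ converges at $(x,u)$ and $f(x,u)\le3x^N$.

Its coefficients are non-negative, and $1\le u^{-1}\le x^{N+3}$. Therefore
$$\sum_{j\le J+1}h_{g,j}\le 3\,x^N\,x^{-g}\,u^{-(J+1)}\le3\,x^{-g}\,x^{(N+3)(J+2)}.$$
For $x\geq2$, we have $N+3\le(e^{x+1}+1)^2+3\le9e^{2x}$. As $J+2=g/R$, we obtain
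\begin{equation}\label{key}
\sum_{j\le J+1}h_{g,j}\le3\left(\frac1x\,\exp\Big(\frac{9\,e^{2x}\log x}{R}\Big)\right)^g\qquad\text{for every }x\geq2.
\end{equation}

If $R\geq e^6$, take $x=\frac13\log R$. Since $9\log x\le e^x$ for $x\geq2$, the right-hand side of \eqref{key} is at most $3\,(3e/\log R)^g\le3\,(9/\log R)^g$. If $1<R<e^6$, then $9/\log R>3/2$ and the same bound follows from \eqref{total}. By \eqref{dim}, this proves the inequality in (1).

Finally, fix $0<\eta<\frac12$ and take $x=(\frac12-\eta)\log R$. The exponential in \eqref{key} then tends to $1$ as $R\to\infty$. Since $\eta$ is arbitrary, this gives the constant $2+o(1)$.
\end{proof}

\begin{Rq}
The proof bounds the numbers $h_{g,j}$, which control the multiplicity of every irreducible representation of $\Sy_{n-1}$. So it also applies to the hairy graph complexes with symmetric or antisymmetric legs.
\end{Rq}

\subsection{Lie bialgebras and moduli spaces of curves}

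In this last part, $d$ is even and $n=0$. Forbidding loop edges does not change the homology for $g\geq2$ \cite[Proposition 3.4]{W1}. Hence $H_j(g,0)$ is the part of loop order $g$ of $H^{g-3-j}(\mathsf{GC}_2)$.

By Borinsky's asymptotic formula \cite{B}, the absolute value of the Euler characteristic is $g!\,(2\pi)^{-g}$, up to a factor polynomial in $g$, when $g$ is even. So the total dimension is at least $g!/7^g$ for large even $g$.

\begin{cor}\label{ends}
Let $J=J(g)=o(g)$ and let $M>0$. For all large $g$, we have
$$\sum_{j\le J\ \text{or}\ j\geq g-J}\dim H_j(g,0)\le\frac{g!}{M^g}.$$
In particular, for $g$ even, the proportion of the homology lying in these degrees tends to $0$ faster than any exponential in $g$.
\end{cor}

\begin{proof}
For $j\le J$, apply Theorem~\ref{main}(1) with $R\to\infty$. By Theorem~\ref{main}(2), the degrees $j\geq g-J$ contribute at most $J^{g+1}\le J\,g!\,(eJ/g)^g$.
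\end{proof}

\begin{exem}
For $g\geq2$, the graph homology of loop order $g$ is the cohomology of the complex of derivations of the minimal model of the PROP of Lie bialgebras which raise the genus by $g$ \cite{MW,W2}. Theorem~\ref{main} and Corollary~\ref{ends} thus bound the deformation cohomology of this PROP.

By \cite{CGP}, the space $H_j(g,0)$ has the same dimension as $\mathrm{Gr}^W_{6g-6}H^{3g-3+j}(\mathcal M_g)$. So, for $g>J+2$,
$$\sum_{i\le 3g-3+J}\dim\mathrm{Gr}^W_{6g-6}H^{i}(\mathcal M_g;\mathbb Q)\le3\,g!\left(\frac{9}{\log\big(g/(J+2)\big)}\right)^g.$$
\end{exem}

\begin{Rq}
For even $g$, the sign of the Euler characteristic alternates with $g/2$. We conjecture that, for every $\varepsilon>0$, Corollary~\ref{ends} remains true with $J=(\frac12-\varepsilon)g$. The method above does not reach a fixed linear range, because the nilpotency index $\nu^2$ grows with $M$.
\end{Rq}

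\end{document}
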